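\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\hg}{\widehat g}
\newcommand{\hOm}{\widehat\Omega}
\newcommand{\eE}{\mathrm{e}}
\newcommand{\an}{\mathrm{a}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\begin{document}
\parskip2pt

\title{The Calabi--Yau equation on symplectic sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
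We prove Yau's theorem, with Donaldson's conjectured a priori estimates, on every symplectic 4-manifold obtained by summing K\"ahler surfaces or orbifolds along complex curves. It holds for a non-empty open set of almost-complex structures and, for each of them, for all volume forms. No symmetry, curvature sign or restriction on $b^+$ is assumed. The manifolds covered realize every finitely presented group, and include exotic rational surfaces that carry no complex structure.
\end{abstract}

\maketitle

\section{Introduction}

On a compact K\"ahler manifold, each K\"ahler class contains exactly one metric with a given, suitably normalized, volume form \cite{Yau}. Donaldson \cite{D} proposed that in real dimension four this should not depend on integrability. Let $(M,\Om)$ be a closed connected symplectic 4-manifold, and let $J$ be an almost-complex structure tamed by $\Om$. Fix a maximal positive subspace $H\subset H^2(M,\R)$ containing $[\Om]$. Given a positive volume form $\sigma$, the \emph{Calabi--Yau problem} asks for a $J$-compatible symplectic form $\om$ with
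\begin{equation}\label{CY}
\om^2=\sigma,\qquad[\om]\in H.
\end{equation}
If $b^+(M)=1$ and $\int\sigma=\int\Om^2$, the second condition says that $[\om]=[\Om]$. There is at most one solution, and Donaldson conjectured that solutions in the class $[\Om]$ obey $C^\infty$ a priori bounds.

Weinkove \cite{W} solved the problem when the Nijenhuis tensor is small, with a threshold that depends on $\sigma$. Tosatti, Weinkove and Yau \cite{TWY} proved the estimates for all $\sigma$ under a pointwise positivity condition on the curvature, which holds near the Fubini--Study structure. They also reduced the general case to an integral bound on a potential; see \cite{GP,T} for later reductions. On manifolds with no K\"ahler structure, solutions have been found by imposing symmetry. Tosatti and Weinkove \cite{TW} treated $T^2$-invariant volume forms on the Kodaira--Thurston manifold. Fino, Li, Salamon and Vezzoni \cite{FLSV} extended this to other $T^2$-bundles over a 2-torus, and argued that a wider theory cannot restrict the class of volume forms. The remaining $T^2$-invariant cases, and an $S^1$-invariant one, are in \cite{BFV1,BFV2}.

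One intended application of the conjecture, that tamed structures admit compatible forms, is the subject of the recent preprint \cite{OAI}. A general existence theorem is announced in the preprint \cite{WZZZ}; we have not verified it. Nothing below depends on either work.

We solve \eqref{CY} for arbitrary volume forms on the manifolds produced by the standard construction of non-K\"ahler examples. Call $(M,\Om)$ a \emph{K\"ahler sum} if it is a symplectic sum of compact K\"ahler surfaces or orbifolds along disjoint complex curves (Section~\ref{sums}). The curves may have any genus and self-intersection. Two curves that are glued need not be biholomorphic, and the gluing map is arbitrary.

\begin{theorem}\label{main}
Let $(M,\Om)$ be a K\"ahler sum, and fix $H$ as above. There is a $C^\infty$-open set $\cU$ of almost-complex structures tamed by $\Om$, containing $\Om$-compatible ones, with the following property. For every $J\in\cU$ and every smooth positive volume form $\sigma$, the problem \eqref{CY} has a unique smooth solution. Each $C^k$ norm of the solution is bounded in terms of $\Om,J,H$ and bounds on $\log(\sigma/\Om^2)$ and finitely many of its derivatives.
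\end{theorem}

In particular, Donaldson's estimates hold for each $J\in\cU$. The set $\cU$ is chosen before $\sigma$, so $\om\mapsto\om^2$ is a bijection from the $J$-compatible symplectic forms with class in $H$ onto all positive volume forms.

\begin{cor}\label{cor}
The conclusion of Theorem~\ref{main} holds for a symplectic form on each of the following:
\begin{enumerate}
\item[(i)] a closed $4$-manifold with any prescribed finitely presented fundamental group;
\item[(ii)] the knot surgery manifold $E(n)_K$, for any fibred knot $K$;
\item[(iii)] the rational blow-down of a projective surface along a chain of rational curves.
\end{enumerate}
\end{cor}

The manifolds $E(1)_K$ are homeomorphic to a rational surface, and some have no complex structure \cite{FS1,Park}. Since they have $b^+=1$, Yau's theorem holds on them in its original form, with a fixed cohomology class.

The proof has three steps.

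\noindent(i) The estimates follow if every $\om$ can be written as $\Om+dd^c\varphi+da+e$, where the 1-form $a$ and the 2-form $e$ are uniformly small. No bound on $da$ or on $\inf\varphi$ is needed (Section~\ref{AK}).

\noindent(ii) Locally, $a$ is a singular integral of $\om$, and the obvious estimate for it diverges logarithmically. Because $\om$ is closed and positive, there is a cancellation that bounds $a$ by the mass of $\om$ times the size of the Nijenhuis tensor. This is why $\cU$ is independent of $\sigma$ (Section~\ref{pot}).

\noindent(iii) We join the K\"ahler pieces by necks of length comparable to $L$, along which the complex structure of the curve changes slowly. The Nijenhuis tensor is then of order $1/L$. The almost-K\"ahler metrics collapse as $L\to\infty$, but slowly enough for an approximate $dd^c$-lemma to survive (Sections~\ref{neck} and~\ref{ddc}).

We do not prove Donaldson's conjecture for every tamed $J$.

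\section{A brief description of K\"ahler sums}\label{sums}

Let $Y\subset M$ be a closed hypersurface, possibly disconnected. Suppose that the characteristics of $Y$ are the orbits of a circle action that has no fixed points and is effective on each component. Then $\tau=\Om|_Y$ is pulled back from an area form on the orbifold $\Sigma=Y/S^1$. If $\theta_0$ is a connection form on $Y$, a neighbourhood of $Y$ can be identified with $Y\times(-s_0,s_0)$ in such a way that
\begin{equation}\label{collar}
\Om=\tau+d(s\theta_0).
\end{equation}
Cut $M$ along $Y$ and collapse the orbits in the boundary. The result is Lerman's symplectic cut \cite{Ler}, a closed symplectic orbifold $X$. It contains two disjoint copies $D^-,D^+$ of $\Sigma$, and with $D=D^-\cup D^+$ we have $X\setminus D=M\setminus Y$. A neighbourhood of $D^\pm$ is a disc bundle in a Hermitian line bundle $\nu^\pm$ associated to $Y$, on which $s=\pm\frac12|w|^2$.

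We say that $(M,\Om)$ is a \emph{K\"ahler sum} if $Y$ can be chosen so that the symplectic form of $X$ is K\"ahler for a complex structure $J_X$ in which $D$ is a complex curve. Statements about $X$ or $\Sigma$ are to be read in uniformizing charts at orbifold points.

Conversely, suppose that $X$ is a compact K\"ahler surface, not necessarily connected. Let $D^\pm$ be disjoint smooth curves whose components are paired so as to have equal genus, equal area and opposite self-intersection. Any orientation-preserving diffeomorphism respecting the pairing, lifted to an anti-isomorphism of the normal bundles, determines a K\"ahler sum \cite{Go,MW}. The same holds for orbifolds with matching Seifert data.

\begin{ex}\label{exK}
If $K$ is a fibred knot, $E(n)_K$ is diffeomorphic to a twisted sum of two copies of a blown-up ruled surface, along a fibre of a holomorphic fibration \cite{FS2}. It is therefore a K\"ahler sum.
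\end{ex}

\begin{ex}\label{exR}
Suppose that a chain of rational curves in a projective surface contracts to a singularity $\{xy=z^p\}/\Z_p$ of the type used in rational blow-down. Perform the weighted blow-up of this singular point. As a second piece, take the weighted projective closure of the Milnor fibre $\{xy=z^p+1\}/\Z_p$. Scale the K\"ahler forms so that the exceptional curve and the curve at infinity have equal area. The sum along these curves is the rational blow-down.
\end{ex}

\begin{ex}
Suppose that a circle acts freely on $(M,\Om)$ with a circle-valued moment map, and let $Y$ be a level set. Then $X$ has a Hamiltonian circle action fixing $D$, so it has an invariant K\"ahler structure by \cite[Theorem~7.1]{K}. This applies to the Kodaira--Thurston manifold with its standard forms. Using the centre of the group, it also applies to every invariant symplectic form on the solvmanifolds of \cite{FLSV} modelled on $\mathit{Nil}^4$ or $\mathit{Sol}^3\times\R$.
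\end{ex}

The next result adapts Gompf's theorem on fundamental groups \cite{Go}. His sums use tori that are not complex, so we use the twisted sums of \cite{FS2} instead.

\begin{prop}\label{group}
Every finitely presented group is the fundamental group of a K\"ahler sum.
\end{prop}

\begin{proof}
Write the group as the quotient of $\pi_1(S)$ by the normal closure of $\gamma_1,\dots,\gamma_n$, where $S$ is a closed Riemann surface. Choose disjoint discs $U_0,\dots,U_n$ in $S$, with complement $S^\circ$. Let $p\colon\widetilde S\to S$ be the double cover that is branched at two points of each disc and trivial over $S^\circ$. Thus $\widetilde S$ consists of two copies of $S^\circ$ joined by $n+1$ annuli.

Let $X_0$ be the minimal resolution of $(\widetilde S\times\C P^1)/\Z_2$, where $\Z_2$ acts by the covering involution and by $z\mapsto-z$. This projective surface is birationally ruled over $S$, so $\pi_1(X_0)=\pi_1(S)$. The image of $\widetilde S\times\{1\}$ is a smooth curve of square zero. It meets a rational curve lying over a branch point transversely in one point, so its removal does not change $\pi_1$.

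Let $\Phi$ be the diffeomorphism of $\widetilde S$ obtained by dragging each $U_i$, $i\ge1$, around $\gamma_i$ in the first copy of $S^\circ$, keeping $U_0$ fixed. Sum two copies of $X_0$ using $\Phi$. The fundamental group of the result is the pushout of $p_*$ and $(p\Phi)_*$, with base point in the annulus over $U_0$. Now $\pi_1(\widetilde S)$ is generated by loops in the two copies of $S^\circ$, together with loops $c_i$ that run to the $i$th annulus in the first copy and return along the mirror path. The two homomorphisms agree on the former. On $c_i$, one is trivial and the other gives a conjugate of $\gamma_i^{\pm1}$. The pushout is therefore the required group.
\end{proof}

Corollary~\ref{cor} follows from Theorem~\ref{main}, this proposition, and Examples~\ref{exK} and~\ref{exR}.

\section{Almost-K\"ahler structures}\label{AK}

Given an almost-complex structure $J$, write a 2-form as $\eta=\eta^{1,1}+\eta^\an$, the sum of its invariant and anti-invariant parts. For any almost-Hermitian metric, the self-dual forms are spanned by the fundamental form and the anti-invariant forms. Set $d^cf=-df\circ J$. If the Nijenhuis tensor is regarded as a map $N\colon\Lambda^{1,0}\to\Lambda^{0,2}$, suitably normalized, then
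\begin{equation}\label{Nij}
(dd^cf)^\an=\operatorname{Re}N(\partial f).
\end{equation}
For a positive $(1,1)$-form $\om$, put $\tr_\om\eta=2\,\om\wedge\eta/\om^2$. If $\om$ is closed, $\Delta_\om f=\tr_\om dd^cf$ is the Laplacian of the associated metric.

In this section $(g,J,\Om)$ is an almost-K\"ahler structure on $M$, and $\om$ is a $J$-compatible symplectic form. We write
\[
\om^2=\eE^F\Om^2,\qquad u=\tr_\Om\om,\qquad v=\tr_\om\Om=\eE^{-F}u.
\]
Then $u\ge2\eE^{F/2}$, and any 1-form satisfies $|\alpha|^2_g\le u|\alpha|^2_\om$ and $|\alpha|^2_\om\le v|\alpha|^2_g$. We use three known results.

\noindent(A) Problem \eqref{CY} has at most one solution, and a solution persists under small deformations of $\sigma$ \cite[Proposition~1]{D}.

\noindent(B) There is a constant $K\ge0$, depending only on bounds for the curvature and torsion of the canonical connection of $(g,J)$, such that
\begin{equation}\label{Boch}
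\Delta_\om\log u\ge-Kv-C.
\end{equation}
The constant $C$ depends also on $\|F\|_{C^2}$, but $K$ does not \cite[Lemma~3.3]{TWY}.

\noindent(C) A bound on $\sup u$ implies bounds on all derivatives of $\om$, in terms of $g,J$ and $F$. See \cite[Sections~4,~5]{TWY} and \cite[Theorem~3.3]{TWs}. As remarked after Theorem~1 of \cite{TWY}, one need not assume $[\om]=[\Om]$.

Let $\cA(J,\Om)$ be the set of $J$-compatible symplectic forms $\om$ with
\[
\int_M\om\wedge\Om\ \le\ \int_M\om^2=\int_M\Om^2.
\]
We say that $(J,\Om)$ has \emph{property $P(\kappa)$} if there is a constant $C_0$ such that every $\om\in\cA(J,\Om)$ has a smooth decomposition
\begin{equation}\label{P}
\om=\Om+dd^c\varphi+da+e,
\end{equation}
in which
\[
|a|_g\le\kappa,\qquad|e|_g\le\kappa,\qquad\varphi\le C_0,\qquad\int_M|\varphi|\,\Om^2\le C_0.
\]

\begin{theorem}\label{crit}
Suppose that $(J,\Om)$ has property $P(\kappa)$ with $\kappa=1/(10K+10)$. Then every $\om\in\cA(J,\Om)$ satisfies $C^\infty$ bounds depending only on $g,J,C_0$ and $F$.
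\end{theorem}

\begin{proof}
By (C), it suffices to bound $u$. Constants may depend on $g,J,C_0$ and $\|F\|_{C^2}$. Integrals are taken with respect to $\om^2$, which is comparable to $\Om^2$.

Since $(\Om+e)^{1,1}\ge\frac12\Om$, the trace of \eqref{P} gives
$-\Delta_\om\varphi\ge\frac12v-2+\tr_\om da$.
As in Yau's second-order estimate, set $w=\log u-A\varphi$, with $A=2K+2$. By \eqref{Boch},
\[
\Delta_\om w\ge v-C+A\tr_\om da.
\]
We have no pointwise control of the last term, so we multiply by $\eE^{5w}$ and integrate by parts. Because $\om$ is closed,
\[
5\int\eE^{5w}|dw|^2_\om+\int\eE^{5w}v\ \le\ C\int\eE^{5w}+5A\int\eE^{5w}|dw|_\om|a|_\om .
\]
The choice of $\kappa$ gives $5A|a|_\om\le\sqrt v$. The last integral can therefore be absorbed, leaving
\[
\int\eE^{5w}\big(|dw|^2_\om+u\big)\le C\int\eE^{5w}.
\]
As $|dw|_g\le\sqrt u\,|dw|_\om$, this bounds $\int|d\eE^{5w}|_g$. The Sobolev embedding $W^{1,1}\subset L^{4/3}$ for the fixed metric $g$ yields
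\begin{equation}\label{RH}
\|\eE^{5w}\|_{L^{4/3}}\le C\|\eE^{5w}\|_{L^1}.
\end{equation}
Both $\int u$ and $\int|\varphi|$ are bounded, so the set $\{w>k\}$ has measure at most $C/k$ for $k>0$. By H\"older's inequality and \eqref{RH},
\[
\int\eE^{5w}\le C\eE^{5k}+Ck^{-1/4}\int\eE^{5w}.
\]
Taking $k$ large bounds $\int\eE^{5w}$. Since $\varphi\le C_0$, we obtain $\int u^5\le C$.

We finish by Moser iteration. From \eqref{Boch} we have $\Delta_\om\log u\ge-Cu$. For $q\ge1$, multiplication by $u^q$ gives
\[
q\int u^q|d\log u|^2_\om\le C\int u^{q+1}.
\]
Hence $\int|du^q|_g\le C\sqrt q\int u^{q+1}$, and
\[
\Big(\int u^{4q/3}\Big)^{3/4}\le C\sqrt q\int u^{q+1}.
\]
Put $p_j=4+(4/3)^j$ and $I_j=\int u^{p_j}$, so that $p_0=5$ and $p_{j+1}=\frac43(p_j-1)$. Then $I_{j+1}\le(C\sqrt{p_j}\,I_j)^{4/3}$. It follows that $(3/4)^j\log I_j$ is bounded above, and its limit is $\log\sup u$.
\end{proof}

\section{The potential}\label{pot}

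Decompositions of a compatible form into a $dd^c$ term and an exact correction appear in \cite{W,Lej}. We need one in which the primitive of the correction is bounded pointwise, even when $\om$ is close to a singular current.

In this section $(M,J,\hg)$ is a closed almost-Hermitian 4-manifold with fundamental form $\hOm$, which need not be closed. We assume \emph{bounded geometry}. This means that every point is the centre of a chart onto a fixed ball in $\C^2$, unitary at the centre, in which $J,\hg,\hg^{-1}$ and their derivatives obey fixed bounds. We also assume that $|\nabla^kN|\le C_k\varepsilon$ for all $k$, where $\varepsilon\le1$. The sign $\lesssim$ hides constants that depend only on finitely many of these bounds. Let $\om$ be a $J$-compatible symplectic form, and put
\[
m=\sup_{x\in M}\int_{B(x,1)}\om\wedge\hOm .
\]

\begin{prop}\label{local}
There is a smooth decomposition $\om=dd^c\varphi_0+da+\varrho$ with
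\[
\varphi_0\lesssim m,\qquad\sup_x\int_{B(x,1)}\big(|\varphi_0|+|d\varphi_0|\big)\lesssim m,\qquad\|\varrho\|_{C^1}\lesssim m,
\]
and
\[
\|a\|_{C^0}+\|\varrho^\an\|_{C^1}\lesssim\varepsilon m.
\]
\end{prop}

The bound on $a$ rests on the following cancellation. Work in one of the charts, with coordinates $y$. Let $J_0$ and $\Om_0$ be the standard structures on $\C^2$. Let $\chi$ be a cut-off function equal to 1 near the origin and supported in a sufficiently small fixed ball.

\begin{lemma}\label{cancel}
If $q$ is a holomorphic quadratic form on $\C^2$ of norm at most $1$, then
\[
\int\chi\,\frac{|\om|}{|y|}\lesssim m,\qquad
\Big|\int\chi\,\frac{q(y)}{|y|^4}\,\Om_0\wedge\om\Big|\lesssim m.
\]
\end{lemma}

\begin{proof}
In this proof, types and $d^c$ refer to $J_0$. Since $J-J_0=O(|y|)$, we can write $\om=\om^\sharp+O(|y||\om|)$, where $\om^\sharp$ is a continuous non-negative $(1,1)$-form. The form $\Theta=dd^c\log|y|$ is non-negative and of size $|y|^{-2}$, while $dd^c|y|$ is comparable to $\Om_0/|y|$. For a large constant $A$, and on a small enough ball,
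\[
\om\wedge dd^c\big(\log|y|+A|y|\big)\ \ge\ \om^\sharp\wedge\Theta+\frac{|\om|}{|y|}\,\Om_0^2 .
\]
Multiply by $\chi$ and apply Stokes' theorem. The origin contributes nothing because $\om$ is smooth, and $d\chi$ is supported away from the origin. We get a version of Lelong's inequality,
\begin{equation}\label{Lelong}
\int\chi\,\om^\sharp\wedge\Theta+\int\chi\,\frac{|\om|}{|y|}\lesssim m.
\end{equation}

Let $E$ be the radial vector field and $T=J_0E$. The $(1,1)$-form $\Xi=q|y|^{-4}\Om_0$ satisfies $\mathcal L_E\Xi=0$ and $\mathcal L_T\Xi=2i\,\Xi$. Define
\[
h=\frac1{2i}\,\Xi(T,E),\qquad b=\frac1{2i}\big(2\,\iota_T\Xi+d^ch\big).
\]
These satisfy the same two equations as $\Xi$. One finds $b(T)=0$ and $b(E)=h$, so Cartan's formula gives $\iota_Tdb=2i\,b$ and $\iota_Edb=-dh$. For any vector $Z$,
\[
(db)^{1,1}(T,Z)=\tfrac12\big(2i\,b(Z)+dh(J_0Z)\big)=\Xi(T,Z).
\]
The $(1,1)$-form $\Xi-(db)^{1,1}$ is thus annihilated by $T$, hence also by $E$, and so it is a multiple of $\Theta$:
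\[
\Xi=(db)^{1,1}+f\,\Theta .
\]
The function $f$ is invariant under dilations and therefore bounded. Consequently
\[
\int\chi\,\Xi\wedge\om=\int\chi\,db\wedge\om+\int\chi f\,\Theta\wedge\om^\sharp+O\Big(\int\chi\,\frac{|\om|}{|y|}\Big).
\]
Since $|b|\lesssim|y|^{-1}$, Stokes' theorem bounds the first term as before. The others are bounded by \eqref{Lelong}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
We use the classical pseudodifferential calculus \cite[Chapter~7]{Tay}, whose constants are uniform under bounded geometry. Write $\tr$ for $\tr_{\hOm}$. Choose a parametrix $Q_1$ for $\tr dd^c$ on functions and a parametrix $Q_2$ for $d^+d^*$ on self-dual forms, with kernels supported near the diagonal:
\[
\tr dd^cQ_1=I-R_1,\qquad d^+d^*Q_2=I-R_2.
\]
The $R_i$ are smoothing, and each $Q_i$ has a constant multiple of $|\xi|^{-2}$ as principal symbol. Define
\[
\varphi_0=Q_1(\tr\om),\quad n=(dd^c\varphi_0)^\an,\quad a=-d^*Q_2n,\quad\varrho=\om-dd^c\varphi_0-da.
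\]
The kernel of $Q_1$ is $-c|y|^{-2}+O(|y|^{-1})$ with $c>0$, so it is bounded above. Its first derivatives are $O(|y|^{-3})$, which is integrable. As $\tr\om>0$, the bounds on $\varphi_0$ follow. By \eqref{Nij}, the local $L^1$ norms of $n$ are $O(\varepsilon m)$.

The self-dual part of $\varrho$ is
\[
\varrho^+=\tfrac12R_1(\tr\om)\,\hOm-R_2n .
\]
Thus $\varrho^+=O(m)$ and $\varrho^\an=O(\varepsilon m)$ in every $C^k$ norm. By its definition, $\varrho$ is locally $O(m)$ in a fixed negative Sobolev space. It satisfies the elliptic system $d\varrho=0$, $d^*\varrho=2d^*\varrho^+$. Interior estimates give $\|\varrho\|_{C^1}\lesssim m$.

Finally, $a$ is obtained from $\tr\om$ by the operator $-d^*Q_2\operatorname{Re}N\partial Q_1$. This has order $-2$, and its symbol seminorms are $O(\varepsilon)$ because it contains $N$ as a factor. The symbol of $\partial$ is linear in the $(1,0)$-part of $\xi$, and so is the symbol of $d^*$ on $(0,2)$-forms. Each component of the principal symbol is therefore $|\xi|^{-4}$ times the real part of a quadratic form in $\xi^{1,0}$. Such a quadratic form is a harmonic polynomial, and in dimension four the Fourier transform preserves expressions of this type up to a constant. In the chart centred at $x$, each component of the kernel at $x$ is thus
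\[
\varepsilon\Big(\frac{\operatorname{Re}q_x(y)}{|y|^4}+O\big(|y|^{-1}\big)\Big),
\]
where $q_x$ is a holomorphic quadratic form of bounded norm. Since $\hOm=\Om_0+O(|y|)$, Lemma~\ref{cancel} gives $|a(x)|\lesssim\varepsilon m$.
\end{proof}

\section{Manifolds with long necks}\label{neck}

From now on $(M,\Om)$ is a K\"ahler sum and $V=\int_M\Om^2$. Stretching the neck of a sum is familiar from Gromov--Witten theory \cite{IP}. Evans \cite{Ev} used neck-stretching to make the Nijenhuis tensor small in $L^2$, and Vernier \cite{V} glued K\"ahler pieces to form almost-K\"ahler metrics. Here we need pointwise smallness of $N$ together with a uniform value of $K$ in \eqref{Boch}. To get the latter, we enter each neck through a cusp of the kind used by Carlson and Griffiths \cite{CG}.

\subsection{The construction}
Let $j$ be a complex structure on $\Sigma$ compatible with $\tau$, and let $\theta$ be a connection form on $Y$. Define $J(j,\theta)$ on $Y\times\R$ by requiring that $d^ct=\theta$ and that the projection to $(\Sigma,j)$ be holomorphic. This structure is integrable, since it is that of a holomorphic line bundle with its zero section removed.

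We may assume that $J_X$ induces the given complex structure on the fibres of $\nu^\pm$. Indeed, two compatible complex structures on a symplectic plane are conjugate by the exponential of a canonical element of $\mathfrak{sp}(2,\R)$. The corresponding quadratic Hamiltonian on $\nu^\pm$, cut off away from $D$, generates an isotopy that fixes $D$ and makes the required change.

Now $J_X$ determines complex structures $j^\pm$ on $\Sigma$ and Chern connections $\theta^\pm$ on $\nu^\pm$. Take $J_X$-holomorphic coordinates $(z,w)$ with $D=\{w=0\}$. They induce holomorphic coordinates $(z',w')$ on $\nu^\pm$, with $z=z'+O(|w'|)$ and $w=w'+O(|w'|^2)$. Comparing $(z,\log w)$ with $(z',\log w')$, and putting $t=\pm\frac12\log|s|+\mathrm{const}$, we see that
\begin{equation}\label{asymp}
J_X=J(j^\pm,\theta^\pm)+O(|s|^{1/2}).
\end{equation}
In this section, $O(\,\cdot\,)$ refers to a cylindrical metric and includes derivatives of every order. Constants are independent of the large parameter $L$.

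Fix $t_0\ge1$ with $\eE^{-2t_0}<s_0$. Reparametrize part of the collar \eqref{collar} by $t\in[t_0,4L-t_0]$, where
\[
s=-\chi_1(t)\,\eE^{-2t}+\chi_1(4L-t)\,\eE^{2(t-4L)}
\]
and the cut-off $\chi_1$ decreases from 1 to 0 on $[2L,2L+1]$. Note that $ds/dt>0$. We call this region the \emph{neck} and its complement the \emph{core}. On the neck, put
\[
r=\min(t,4L-t),\qquad\la^2=\frac1{t^2}+\frac1{(4L-t)^2}+\frac1L,\qquad\mu(t)=\delta\int_{2L}^t\la^2 ,
\]
where $\delta>0$ is a small constant. Then
\begin{equation}\label{lambda}
|\mu|\le4\delta,\qquad\la^{-1}\le\min(r,\sqrt L),\qquad|\partial_t^k\la|\lesssim\la^{k+1}.
\end{equation}

Choose a path $(j_t,\theta_t)$, given by a fixed smooth function of $t/L$, that equals $(j^-,\theta^-)$ for $t\le L$ and $(j^+,\theta^+)$ for $t\ge3L$. Set
\[
\vartheta_t=\theta_t+\frac\mu{\mu'}\,\partial_t\theta_t,\qquad\tau_t=\tau+\mu\,d_Y\theta_t .
\]
The $\vartheta_t$ are uniformly bounded connection forms whose $t$-derivatives are $O(1/L)$. For small $\delta$ we have $\tau_t\ge\frac12\tau$.

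Define $J'$ to be $J_X$ on the core and where $r\le L-1$, and to be $J(j_t,\vartheta_t)$ where $r\ge L$. On the remaining unit segments the two differ by $O(\eE^{-L})$, and we interpolate.

Similarly, define a 1-form $\beta$ to be $\mu\,d^ct$, computed with $J_X$, where $t_0+1\le r\le L-1$, and to be $\mu\,\theta_t$ where $r\ge L$. Interpolate in between. On each segment $t_0\le r\le t_0+1$, take a primitive $f$ of $\mu$ that vanishes at $r=t_0$, and continue $\beta$ as $d^c(\chi_2f)$, where the cut-off $\chi_2$ vanishes near the core. Set $\beta=0$ on the core, and put $\Om'=\Om+d\beta$. By \eqref{collar} and \eqref{asymp}, on the neck
\begin{equation}\label{model}
\Om'=\tau_t+\delta\la^2\,dt\wedge\vartheta_t+O(\eE^{-r}+\eE^{-L}).
\end{equation}
Let $\hg$ be a $J'$-Hermitian metric that is fixed near the core and, on the rest of the neck, is the $J'$-invariant part of $dt^2+\vartheta_t^2+\tau(\cdot,j_t\cdot)$. We split a vector on the neck as $Z=Z_h+Z_v$, with $Z_h\in\ker dt\cap\ker\vartheta_t$ and $Z_v$ tangent to the fibre over $\Sigma$.

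\begin{lemma}\label{Moser}
If $\delta$ is small and $L$ is large, $\Om'$ is a symplectic form isotopic to $\Om$. It is compatible with an almost-complex structure $J''=J'+O(\eE^{-L/2})$.
\end{lemma}

\begin{proof}
On the core and where $r\le L-1$, the form $d\beta$ is $dd^c$ of a function, so $\Om'$ has type $(1,1)$ for $J_X$. Away from the core,
\[
\Om'=\Om+\delta\la^2dt\wedge d^ct+\mu\,dd^ct .
\]
Evaluate this on $(Z,J_XZ)$, for $r$ large. The first term is at least $c|Z_h|^2$. The second is at least $c\delta r^{-2}|Z_v|^2-C\delta|Z_h|^2$. The third is at most $C\delta(|Z_h|^2+\eE^{-r}|Z_v|^2)$ in absolute value. For small $\delta$ the sum is therefore positive when $r\ge r_1$, with $r_1$ independent of $\delta$ and $L$. On the fixed region $r\le r_1$ we have $\Om'=\Om+O(\delta)$, which is also positive for small $\delta$. We now fix $\delta$.

Where $r\ge L-1$, \eqref{model} shows that $\Om'$ is within $O(\eE^{-L})$ of a $J'$-compatible form whose eigenvalues are at least $c/L$. Polar decomposition of $\Om'$, relative to the metric defined by $(\Om')^{1,1}$, gives $J''$.

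At each point, $\Om$ and $\Om'$ tame a common complex structure. Where $r\le L$, and on the core, we can take $J_X$. Where $r\ge L$ we can take $J'$, because
\[
\Om(Z,J'Z)\ge c|Z_h|^2+\frac{ds}{dt}\big(|Z_v|^2-C|Z_v||Z_h|\big)
\]
and $ds/dt$ is small and positive. The segment from $\Om$ to $\Om'$ thus consists of cohomologous symplectic forms, and Moser's theorem applies.
\end{proof}

\subsection{Uniform bounds}
To obtain an open set in Theorem~\ref{main}, we allow small perturbations. Call a sequence of almost-K\"ahler structures $(g_L,J_L,\Om_L)$, with $L\to\infty$, \emph{admissible} if
\[
J_L=J'+O(\eE^{-L/2}),\qquad\Om_L=\Om'+O(\eE^{-L/2}),\qquad\int_M\Om_L^2=V.
\]
We abbreviate $g_L$ to $g$, and replace $\hg$ by its $J_L$-invariant part. The metric $g$ collapses along the circle orbits. Its H\"older norms are defined after pulling back by the exponential map to balls of a fixed radius in the tangent spaces.

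\begin{lemma}\label{bounds}
The following hold uniformly along an admissible sequence.
\begin{enumerate}
\item[(a)] $(J_L,\hg)$ has bounded geometry, its volume and diameter are $O(L)$, and $N=O(1/L)$.
\item[(b)] The curvature of $g$, the tensor $J_L$, and all their covariant derivatives are bounded with respect to $g$. Moreover $L^{-1}\hg\lesssim g\lesssim\hg$, and a $g$-ball of radius $\rho\le1$ has volume at least $c\rho^4L^{-1/2}$.
\item[(c)] If $\zeta$ is an anti-invariant $2$-form and $\eta$ is any $2$-form, then
\begin{gather*}
\|\zeta\|_{L^2(g)}\lesssim L^{1/2}\|\zeta\|_{C^0(\hg)},\qquad
\|\zeta\|_{C^{1/2}(g)}\lesssim L^{3/4}\|\zeta\|_{C^1(\hg)},\\
\|\eta\|_{C^{1/2}(\hg)}\lesssim\|\eta\|_{C^{1/2}(g)}.
\end{gather*}
\item[(d)] Every $\om\in\cA(J_L,\Om_L)$ has local mass $m\lesssim1$ with respect to $\hg$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Where $J'\ne J_X$, it differs on each unit segment of the neck by $O(1/L)$ from an integrable structure $J(j,\theta)$. The other assertions are clear from the construction.

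(b) Near the core the two metrics are uniformly equivalent, with all derivatives. On the neck, let $e^1,e^2$ be a local orthonormal coframe for $\tau(\cdot,j_t\cdot)$, pulled back from $\Sigma$. Consider the coframe
\begin{equation}\label{frame}
\la\,dt,\qquad\la\,\vartheta_t,\qquad e^1,\qquad e^2 .
\end{equation}
We have $d(\la\,dt)=0$, $de^i=d_Ye^i+dt\wedge\partial_te^i$, and
\[
d(\la\vartheta_t)=\frac{\la'}{\la^2}\,\la dt\wedge\la\vartheta_t+\la\,d_Y\vartheta_t+\la dt\wedge\partial_t\vartheta_t .
\]
The structure functions of \eqref{frame} are circle-invariant. By \eqref{lambda}, they are bounded together with all their derivatives along the dual frame. The same holds for the coefficients of $J(j_t,\vartheta_t)$ and of the leading terms of \eqref{model}. The errors are $O(\eE^{-r}+\eE^{-L/2})$, which absorbs every power of $\la^{-1}$. Hence $g$ is uniformly equivalent to the metric for which \eqref{frame} is orthonormal, and the curvature bounds and metric comparisons follow.

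A $g$-ball of radius $\rho$ in the neck contains at least $c/\la$ disjoint $\hg$-balls of radius $c\rho$, spaced along the $t$-direction. Each has $g$-volume comparable to $\la^2\rho^4$. Since $\la\ge L^{-1/2}$, the volume bound follows.

(c) The $L^2$ norm of $\zeta$ is $(\int\zeta\wedge\zeta)^{1/2}$ in either metric, so the first inequality follows from (a). For the second, write $\zeta=\operatorname{Re}(f\Psi)$ locally on the neck, where $\Psi$ is a $(2,0)$-form equal to $(dt+i\vartheta_t)\wedge(e^1+ie^2)$ up to the errors above. Then $\la\Psi$ is bounded in $C^1(g)$, while
\[
|f/\la|\lesssim L^{1/2}\|\zeta\|_{C^1(\hg)},\qquad|d(f/\la)|_g\lesssim L\,\|\zeta\|_{C^1(\hg)} .
\]
Interpolation gives the claim. For the third, note that the components of $\eta$ in the coframe $(dt,\vartheta_t,e^1,e^2)$ are its components in \eqref{frame} multiplied by $1$, $\la$ or $\la^2$, and that $g\lesssim\hg$.

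(d) Within bounded distance of the core we have $\hOm\lesssim\Om_L$, and $\int\om\wedge\Om_L\le V$ suffices. Given any other unit segment, choose a function $k(t)$ that is compactly supported in the neck and uniformly bounded in $C^1$. We can arrange that $k'\ge1$ on the segment, and that $k'\ge0$ except on a fixed interval near $t_0$. For a uniform constant $C$, the $(1,1)$-part of
\[
d(k\theta_0)+C\,\Om_L=k'dt\wedge\theta_0+k\,d\theta_0+C\,\Om_L
\]
is non-negative everywhere, and at least $c\,\hOm$ on the segment. Its integral against $\om$ is at most $CV$.
\end{proof}

\section{The $dd^c$-lemma revisited}\label{ddc}

\begin{theorem}\label{global}
Let $(J_L,\Om_L)$ be an admissible sequence and let $\kappa>0$. Then $(J_L,\Om_L)$ has property $P(\kappa)$ for all sufficiently large $L$.
\end{theorem}

\begin{proof}
Let $\om\in\cA(J_L,\Om_L)$. Implied constants will be independent of both $L$ and $\om$. By Lemma~\ref{bounds}(a),(d), Proposition~\ref{local} applies with $\varepsilon=1/L$ and $m\lesssim1$. Thus
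\[
\om=d\alpha+\varrho,\qquad\alpha=d^c\varphi_0+a,
\]
and $\alpha$ has bounded $L^1$ norm on unit $\hg$-balls. Put $c_\om=V^{-1}\int\om\wedge\Om_L$, which lies in $(0,1]$. Since $\int(\varrho-c_\om\Om_L)\wedge\Om_L=0$, we can solve Poisson's equation for a function $\psi$ such that the closed form
\begin{equation}\label{eta}
\eta=\varrho-c_\om\Om_L-dd^c\psi
\end{equation}
satisfies $\eta\wedge\Om_L=0$. Normalize $\psi$ to vanish at some point, and set
\[
B=1+\|d\psi\|_{C^1(\hg)},\qquad\text{so that}\quad|\psi|\lesssim LB.
\]
We first estimate $\eta$ in terms of $B$, and then show that $B$ is bounded.

\smallbreak\noindent\textit{Step 1: the remainder.}
The self-dual part of $\eta$ with respect to $g$ is $\eta^+=\eta^\an$. By \eqref{Nij} and Proposition~\ref{local}, $\|\eta^+\|_{C^1(\hg)}\lesssim B/L$. Lemma~\ref{bounds}(c) gives
\[
\|\eta^+\|_{L^2(g)}\lesssim L^{-1/2}B,\qquad\|\eta^+\|_{C^{1/2}(g)}\lesssim L^{-1/4}B.
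\]
Because $[\eta]=[\om]-c_\om[\Om_L]$,
\begin{equation}\label{square}
\|\eta^+\|^2_{L^2(g)}-\|\eta^-\|^2_{L^2(g)}=\int_M\eta^2=(1-c_\om^2)V\ge0 .
\end{equation}
Hence $\|\eta\|_{L^2(g)}\lesssim L^{-1/2}B$. Apply Schauder estimates to $d\eta=0$, $d^*\eta=2d^*\eta^+$, on balls in the tangent spaces. By Lemma~\ref{bounds}(b) they are uniform, and
\[
\|\eta\|_{C^{1/2}(g)}\lesssim L^{-1/4}B+\sup|\eta|_g .
\]
Comparing $|\eta|_g$ with its mean over a ball of radius $\rho$, and using the volume bound,
\[
\sup|\eta|_g\lesssim\rho^{1/2}\|\eta\|_{C^{1/2}(g)}+\rho^{-2}L^{1/4}\|\eta\|_{L^2(g)} .
\]
A small fixed $\rho$ now yields
\begin{equation}\label{small}
\|\eta\|_{C^{1/2}(g)}\lesssim L^{-1/4}B .
\end{equation}
By \eqref{eta} and Lemma~\ref{bounds}(c), it follows that
\begin{equation}\label{hess}
\|dd^c\psi\|_{C^{1/2}(\hg)}\lesssim1+L^{-1/4}B .
\end{equation}

\smallbreak\noindent\textit{Step 2: the flux through a neck.}
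The equation for $\psi$ can be written
\begin{equation}\label{Poisson}
dd^c\psi\wedge\Om_L=(\om-c_\om\Om_L)\wedge\Om_L-d\alpha\wedge\Om_L .
\end{equation}
The first term on the right has $L^1$ norm at most $2V$. Multiplying by $\psi$ and integrating by parts gives
\begin{equation}\label{energy}
\int_Md\psi\wedge d^c\psi\wedge\Om_L\lesssim\sup|\psi|+B\|\alpha\|_{L^1(\hg)}\lesssim LB .
\end{equation}
Fix a bump function $\chi\ge0$ on $(0,1)$ with integral 1. On a given component of the neck, define
\[
I(t_1)=\int\chi(t-t_1)\,dt\wedge d^c\psi\wedge\Om_L .
\]
By the Cauchy--Schwarz inequality, $I(t_1)^2$ is at most a constant times the part of the integral \eqref{energy} over $t_1\le t\le t_1+1$. There are at least $L$ disjoint segments of this kind, so $|I(t_1)|\lesssim\sqrt B$ for some $t_1$.

For any other $t_2$, the difference $I(t_1)-I(t_2)$ equals $-\int k\,dd^c\psi\wedge\Om_L$. Here $|k|\le1$, and $dk$ is bounded and supported on two unit segments. By \eqref{Poisson}, this difference is bounded. Therefore
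\begin{equation}\label{flux}
|I|\lesssim\sqrt B
\end{equation}
along every component of the neck.

\smallbreak\noindent\textit{Step 3: $B$ is bounded for large $L$.}
Otherwise there is a subsequence $L\to\infty$, with forms $\om$, for which $B\to\infty$. Choose points $x_L$ at which $|d\psi|+|\nabla d\psi|\ge B/4$ in the metric $\hg$. By \eqref{hess} and Schauder estimates, the functions $(\psi-\psi(x_L))/B$ are bounded in $C^{2,1/2}$ on $\hg$-balls of any fixed radius about $x_L$.

Pass to a further subsequence. If $x_L$ stays within bounded distance of the core, $(M,J_L,\hg,x_L)$ converges to a component of $(X\setminus D,J_X)$, with cylindrical ends. Otherwise it converges to a component of $Y\times\R$ with a structure $J(j,\theta)$. In both cases the limit is the complement of disjoint curves in a compact connected complex orbifold $\overline X$. In the second case $\overline X$ is a ruled surface. The forms $\Om_L$ converge to a closed form that, by \eqref{model}, is asymptotic on each end to the pull-back of a positive area form from the curve at infinity.

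The functions converge in $C^2_{\mathrm{loc}}$ to a non-constant function $\psi_\infty$ with bounded gradient. By \eqref{hess}, it is pluriharmonic. Near a curve at infinity $\{w=0\}$, the closed holomorphic form $\partial\psi_\infty$ has bounded coefficients relative to $dz$ and $dw/w$. It thus has at most a logarithmic pole, with constant residue. The residue is real because $\psi_\infty$ is real and single-valued. Hence $\psi_\infty-A\log|w|$ extends pluriharmonically across the curve, for a real constant $A$.

As one goes out along this end, the flux of $\psi_\infty$ tends to a non-zero multiple of $A$. But \eqref{flux}, divided by $B$, shows that this flux vanishes identically. So $A=0$ on every end, and $\psi_\infty$ extends to a pluriharmonic function on $\overline X$. It is then constant, a contradiction.

\smallbreak\noindent\textit{Step 4: the decomposition.}
Equation \eqref{P} holds for $\Om_L$, with
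\[
\varphi=\varphi_0+\psi,\qquad e=\eta+(c_\om-1)\Om_L .
\]
Since $B$ is bounded, \eqref{square} gives $1-c_\om\lesssim1/L$, and \eqref{small} then gives $|e|_g\lesssim L^{-1/4}$. Also
\[
|a|_g\lesssim L^{1/2}|a|_{\hg}\lesssim L^{-1/2}.
\]
Both are at most $\kappa$ for large $L$. For each such $L$, Proposition~\ref{local} and the bound $|\psi|\lesssim L$ control $\sup\varphi$ and $\int|\varphi|\,\Om_L^2$ independently of $\om$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The diffeomorphism given by Lemma~\ref{Moser} acts trivially on cohomology. It therefore suffices to find, for one large integer $L$, a suitable neighbourhood of $J''$ in the space of structures tamed by $\Om'$.

Represent $H$ by a space of closed forms. For any metric, the map $(\alpha,h)\mapsto(d\alpha+h)^+$, with $\alpha$ a 1-form and $h\in H$, is onto the self-dual forms, because $H$ is a maximal positive subspace. Given $J$ near $J''$, use the metric defined by the $J$-invariant part of $\Om'$, and solve
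\[
(d\alpha+h)^+=-(\Om')^\an .
\]
By elliptic estimates we can take $d\alpha+h\to0$ in $C^\infty$ as $J\to J''$. A constant multiple $\Om_J$ of $\Om'+d\alpha+h$ is then a $J$-compatible symplectic form with $[\Om_J]\in H$ and $\int\Om_J^2=V$. Choose an open neighbourhood $\cU_L$ of $J''$, consisting of structures tamed by $\Om'$, on which $(J,\Om_J)$ is within $\eE^{-L}$ of $(J'',\Om')$ in $C^L(\hg)$.

Every choice of $J_L\in\cU_L$ gives an admissible sequence $(J_L,\Om_{J_L})$. By Lemma~\ref{bounds}(b), one constant $K$ in \eqref{Boch} serves for the whole sequence. By Theorem~\ref{global}, the hypothesis of Theorem~\ref{crit} holds for all its terms with $L$ large. Hence there is an $L$ for which this hypothesis holds for $(J,\Om_J)$ for \emph{every} $J\in\cU_L$; otherwise we could select a sequence of exceptions. Fix such an $L$, and let $\cU=\cU_L$.

Take $J\in\cU$ and a volume form $\sigma$. After scaling, we may assume that $\int\sigma=V$. Consider \eqref{CY} for the volume forms $(1-s)\Om_J^2+s\sigma$, with $0\le s\le1$. At $s=0$ it is solved by $\Om_J$, and by (A) the set of $s$ for which it is solvable is open. For any solution $\om$, the classes $[\om]$ and $[\Om_J]$ have square $V$ and lie in the positive-definite space $H$. The Cauchy--Schwarz inequality gives $\int\om\wedge\Om_J\le V$, so $\om\in\cA(J,\Om_J)$. Theorem~\ref{crit} provides $C^\infty$ bounds independent of $s$, so the set is also closed. We obtain a solution at $s=1$ with the stated bounds, and it is unique by (A).
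\end{proof}

\subsection{Conclusion}
The K\"ahler pieces were used to make $N$ small while keeping $K$ bounded. Sections~\ref{AK} and~\ref{pot} apply to any almost-K\"ahler 4-manifold, and there the form $a$ is bounded independently of the volume form. For a general $J$, however, it need not be small, and the absorption in the proof of Theorem~\ref{crit} fails. The method therefore does not settle Donaldson's conjecture for structures with large Nijenhuis tensor, such as an arbitrary invariant structure on a quotient of $\mathit{Sol}^3\times\R$. Theorem~\ref{main} suggests an intermediate question: does every closed symplectic 4-manifold carry at least one compatible $J$ for which \eqref{CY} can be solved for all $\sigma$?

\end{document}
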